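\documentclass[a4paper,12pt]{article}
\usepackage[left=2cm,right=2cm,top=2cm,bottom=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,cite,hyperref}

\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\vv}{\varphi}
\newcommand{\iy}{\infty}
\newcommand{\R}{\mathcal R}
\newcommand{\diag}{\mathrm{diag}}
\DeclareMathOperator*{\Res}{Res}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\supp}{supp}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ip}[thm]{Inverse Problem}
\allowdisplaybreaks

\begin{document}

\begin{center}
{\large\bf Uniqueness for the non-self-adjoint inverse spectral problem\\ on an arbitrary compact Riemannian manifold}
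\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{0.5cm}

{\bf Abstract.} The Schr\"odinger operator with a bounded complex-valued potential and a complex Robin condition is studied on a given compact Riemannian manifold of dimension $n\ge2$. We prove that the eigenvalues and the generalized weight operators determine the potential and the boundary coefficient. Nothing is assumed about the geodesics, the topology, or the eigenvalue multiplicities. Moreover, the Cauchy data at a single value of the spectral parameter already determine the potential. This solves the Calder\'on problem for bounded complex potentials on every given smooth compact manifold.

\vspace{1cm}

\section{Introduction}

This paper is devoted to the recovery of non-self-adjoint differential operators from their generalized spectral data in several space variables.

Let $(\Omega,g)$ be a smooth compact connected Riemannian manifold of dimension $n\ge2$ with nonempty smooth boundary and outward normal $\nu$. Denote by $L=L(q,h)$ the boundary value problem
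\begin{gather}\label{eqv}
-\Delta u+q(x)u=\la u \quad\text{in }\Omega,\\ \label{bc}
\partial_\nu u+h(x)u=0\quad\text{on }\partial\Omega,
\end{gather}
where $q\in L_\iy(\Omega)$ and $h\in L_\iy(\partial\Omega)$ are complex-valued. The spectrum of $L$ is discrete, and $\{\la_k\}$ will denote the distinct eigenvalues. For other values of $\la$, the {\it Weyl operator} $M(\la)$ in $L_2(\partial\Omega)$ is defined by $M(\la)f=u|_{\partial\Omega}$, where $u\in H^1(\Omega)$ is the weak solution of \eqref{eqv} with $\partial_\nu u+hu=f$. It is meromorphic in $\la$. We call the finite rank operators
$$
M_{k,j}:=\Res_{\la=\la_k}(\la-\la_k)^jM(\la),\quad j\ge0,
$$
the {\it generalized weight operators}, and we call $\{\la_k,M_{k,j}\}$ the {\it generalized spectral data} (GSD). If $\la_k$ is algebraically simple with the eigenfunction $\vv_k$, then only $M_{k,0}$ is nonzero, and its kernel equals $-\alpha_k^{-1}\vv_k(x)\vv_k(y)$, where $\alpha_k=\int_\Omega\vv_k^2$ is the usual weight number.

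\begin{ip}\label{ip}
Given $(\Omega,g)$ and the GSD, find $q$ and $h$.
\end{ip}

On an interval, this problem is well understood. For the classical theory we refer to \cite{FY01}. Buterin \cite{But07} introduced the GSD for multiple eigenvalues and proved uniqueness. Bondarenko \cite{Bon20} obtained local solvability and stability under splitting of multiple eigenvalues, and later uniform stability \cite{Bon24}. In those studies all but finitely many eigenvalues are simple and well separated. This property is lost in several variables.

For Euclidean domains, uniqueness from spectral data was established by Nachman, Sylvester and Uhlmann \cite{NSU88} and by Novikov \cite{Nov88}. On a general manifold, the {\it self-adjoint} problem with smooth coefficients is solved by the boundary control method of Belishev and Kurylev \cite{BK92,KKL01}, with no geometric restrictions. That method uses the fact that the data determine the norms of waves. In the {\it non-self-adjoint} case the data determine only a bilinear pairing of waves, and this is a serious obstacle. Kurylev and Lassas \cite{KL97,KL00} overcame it under the Bardos--Lebeau--Rauch geometric control condition, which excludes trapped geodesics. They also recovered the metric and first order terms. Results under convexity assumptions can be found in \cite{KKLO19}. To our knowledge, uniqueness for Inverse Problem~\ref{ip} on a general manifold of dimension $n\ge3$ has remained open, even for smooth $q$.

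A closely related question is the Calder\'on problem, in which $\la$ is fixed. The potential is known to be determined in Euclidean domains \cite{SU87,Buk08}, on surfaces under some smoothness of $q$ \cite{GT11}, and on certain manifolds conformal to a part of a cylinder \cite{DKSU09,DKLS16}. The recent preprint \cite{OAI26} states that a smooth real metric is determined by zero-frequency measurements on a boundary patch. That statement concerns the self-adjoint operator $\Delta$, and it covers neither complex nor nonsmooth potentials.

Our aim is to prove uniqueness for Inverse Problem~\ref{ip} with no geometric assumptions. We deduce it from the corresponding result for the Calder\'on problem. The manifold and its metric are regarded as known, the whole boundary is observed, and first order terms are not considered.

The proof deals with a {\it mixed Green function} $K(x,y)$, which satisfies the equation with one potential in $x$ and the equation with another potential in $y$. It plays the role of the products of solutions of two equations in the method of spectral mappings \cite{FY01}. We continue $K$ to all $x\ne y$, and then show that its singularity is that of an ordinary Green function. To the best of our knowledge, continuation of a mixed Green kernel by pairs of Carleman weights, followed by estimates on shrinking spheres, is also the plan of \cite{OAI26}. We claim no priority for this plan, and we use no result of that preprint. The main point here is that both steps can be carried out in a conformal metric of {\it negative curvature}. Convexity of the distance then gives the continuation, and it also gives the right sign in an energy identity, in which the potentials are never differentiated. The continuation lemmas adapt the arguments of Ehrenpreis \cite{Ehr61} and Zahariuta \cite{Zah76} from complex analysis. The energy identity is of the type used in integral geometry \cite{PS88,Ami01}. The existence of negatively curved metrics on arbitrary open manifolds goes back to Gromov \cite{Gro69}.

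The results are stated in Section~2, and Section~3 collects the tools. The mixed Green function is continued in Section~4, and its singularity is found in Section~5. The proofs of the main results are completed in Section~6.

\section{Main Results}

Together with $L$, we consider a problem $\tilde L=L(\tilde q,\tilde h)$ on the same manifold. The objects related to it are marked by a tilde.

\begin{thm}\label{thm:gsd}
If $L$ and $\tilde L$ have the same GSD, then $q=\tilde q$ a.e. in $\Omega$ and $h=\tilde h$ a.e. on $\partial\Omega$.
\end{thm}

This will be derived from the following theorem for a fixed spectral parameter.

\begin{thm}\label{thm:cal}
Let $q_1,q_2\in L_\iy(\Omega)$ be complex-valued. Suppose that
\begin{equation}\label{orth}
\int_\Omega(q_1-q_2)u_1u_2=0
\end{equation}
for all $u_j\in H^1(\Omega)$ satisfying $-\Delta u_j+q_ju_j=0$, $j=1,2$. Then $q_1=q_2$ a.e. In particular, the set of the Cauchy data $(u,\partial_\nu u)|_{\partial\Omega}$ of the $H^1$-solutions of $-\Delta u+qu=0$ determines $q$.
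\end{thm}

The last assertion follows from the first one by Green's formula. In turn, Theorem~\ref{thm:cal} reduces to a problem on a closed manifold, observed from an arbitrarily small open set.

\begin{thm}\label{thm:green}
Let $(N,g)$ be a smooth closed connected Riemannian manifold of dimension $n\ge2$, and let $O\subset N$ be open and nonempty. Let $q_1,q_2\in L_\iy(N)$ be complex-valued, and let the operators $P_j=-\Delta+q_j$ be invertible, with the Green functions $G_j(x,y)$. If $G_1=G_2$ on $O\times O$, then $q_1=q_2$ a.e. in $N$.
\end{thm}

We also obtain conditional stability, without a rate. As in \cite{Bon20}, the data are compared on a contour, so the multiplicities of the two spectra may differ.

\begin{cor}\label{cor:stab}
Fix a circle $\Gamma\subset\mathbb C$ and $Q>0$. For every $\eps>0$ there exists $\de>0$ with the following property. If the $L_\iy$-norms of $q,\tilde q,h,\tilde h$ do not exceed $Q$, and $\|M(\la)-\tilde M(\la)\|\le\de$ for all $\la\in\Gamma$ outside the two spectra, then
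$$
\|q-\tilde q\|_{H^{-1}(\Omega)}+\|h-\tilde h\|_{H^{-1}(\partial\Omega)}\le\eps.
$$
\end{cor}

\section{Preliminaries}

In Sections 3--5, the hypotheses of Theorem~\ref{thm:green} are in force. The letters $C$ and $c$ stand for positive constants, $d$ is the Riemannian distance, $\diag$ is the diagonal of $N\times N$, and $\|\cdot\|_U$ is the norm in $L_2(U)$.

For $u\in C_0^\iy(O)$, we have $P_2^{-1}P_1u=u$ in $O$, so $P_1u=P_2u$. Hence $q_1=q_2$ in $O$. By shrinking $O$, we assume that it is a small ball.

Solutions of $P_ju=0$ belong to $W^{2,s}_{loc}$ for all $s<\iy$. The functions $G_j$ are symmetric. By duality, $G_j(\cdot,y)$ is bounded in $L_s(N)$ uniformly in $y$ whenever $1<s<\iy$ and $n/s>n-2$. Interior estimates therefore give the crude bounds
\begin{equation}\label{estG}
|G_j(x,y)|\le C\,d(x,y)^{3/2-n},\qquad|\nabla_xG_j(x,y)|\le C\,d(x,y)^{1/2-n}.
\end{equation}

A smooth real function $\phi$ is called a {\it Carleman weight} at $x_0$ if $\nabla\phi(x_0)\ne0$ and, in some metric conformal to $g$,
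\begin{equation}\label{horm}
\Hess\phi(e,e)+\Hess\phi(e',e')>0\quad\text{at }x_0
\end{equation}
for $e=\nabla\phi/|\nabla\phi|$ and all unit vectors $e'\perp e$. We need three standard facts (see \cite[Chapter~VIII]{Hor63} and \cite{LRL12}). Here $P$ is either of the operators $P_j$.

\smallskip
(A) {\it Carleman estimate.} If $\phi$ is a Carleman weight at $x_0$, then for a small ball $X$ around $x_0$ and all large $\tau$,
\begin{equation}\label{carl}
\|e^{\tau\phi}u\|_X\le C\|e^{\tau\phi}Pu\|_X,\qquad u\in H_0^2(X).
\end{equation}
The full estimate has $\tau^{3/2}\|e^{\tau\phi}u\|+\tau^{1/2}\|e^{\tau\phi}\nabla u\|$ on the left. For this reason, neither bounded lower order terms nor a conformal factor affect it.

(B) {\it Propagation of smallness.} If $Y$ is open and connected, and $Y_0,Y'\Subset Y$ are nonempty and open, then there is $\theta>0$ such that $\|u\|_{Y'}\le C\|u\|_{Y_0}^\theta\|u\|_Y^{1-\theta}$ for all solutions of $Pu=0$ in $Y$. In particular, unique continuation holds.

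(C) {\it Three balls.} Let $B_t$ be concentric geodesic balls, and let $2R$ be less than the injectivity radius. For every $\kappa\in(0,1)$ there exist $\eps\in(0,R)$ and $C$ such that the solutions in $B_{2R}$ satisfy
$$
\|u\|_{B_{R+\eps}}\le C\|u\|_{B_{R-\eps}}^{1-\kappa}\|u\|_{B_{2R}}^{\kappa}.
$$
Indeed, the usual proof, with a fixed radial weight $\phi(t)=e^{-\mu t}$ and a cutoff equal to one for $R-2\eps\le t\le 3R/2$, gives the exponent $\frac{\phi(R-2\eps)-\phi(R+\eps)}{\phi(R-2\eps)-\phi(3R/2)}=O(\eps)$.

\smallskip
The next lemma supplies the metrics that we need.

\begin{lem}\label{lem:conf}
Let $\rho$ be a smooth real function on a Riemannian manifold, with $\nabla\rho\ne0$ on a compact set $S$. Put $\vv=pe^{\mu\rho}$. There exists $\mu>0$ such that, for all large $p$, the metric $\hat g=e^{2\vv}g$ has negative sectional curvature on $S$.
\end{lem}

\begin{proof}
For a tangent two-plane $\Pi$, let $\nabla^\Pi\rho$ and $\nabla^\perp\rho$ be the components of $\nabla\rho$ in $\Pi$ and in $\Pi^\perp$. The formula for a conformal change of curvature reads
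\begin{equation}\label{curv}
e^{2\vv}\sec_{\hat g}\Pi=\sec_g\Pi-\mu\vv\,\mathrm{tr}_\Pi\Hess\rho-\mu^2\vv|\nabla^\Pi\rho|^2-\mu^2\vv^2|\nabla^\perp\rho|^2.
\end{equation}
If $\vv\ge1$ on $S$, the right-hand side is at most $\vv(C+C\mu-c\mu^2)$ there. We choose first $\mu$ and then $p$.
\end{proof}

For functions of two variables, put $P_x:=-\Delta_x+q_1(x)$ and $P_y:=-\Delta_y+q_2(y)$. A {\it bisolution} in an open subset of $N\times N$ is a function $K\in L_{2,loc}$ such that
$$
P_xK=P_yK=0.
$$
It satisfies the elliptic equation $(P_x+P_y)K=0$. So it belongs to $H^2_{loc}\cap C^1$ and has the unique continuation property. Its restrictions $K(x,\cdot)$ and $K(\cdot,y)$ are solutions for $P_2$ and $P_1$, respectively. Interior estimates, applied in each variable in turn, show that $K$ locally belongs to the Hilbert tensor product $H^2\otimes H^2$.

By a bisolution {\it near} a set $S$ we mean a bisolution in some neighborhood of $S$. Two of them are identified if their germs agree at all points of $S$. As for any sheaf on a metric space, a locally compatible family of germs at the points of $S$ defines a bisolution near $S$.

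\section{Continuation of the Mixed Green Function}

Since $q_1=q_2$ in $O$ and $G_1=G_2$ on $O\times O$, the formula
\begin{equation}\label{defK}
K(x,y):=\begin{cases}G_1(x,y),&y\in O,\\ G_2(x,y),&x\in O,\end{cases}\qquad x\ne y,
\end{equation}
defines a bisolution. The goal of this section is the following assertion.

\begin{prop}\label{prop:cont}
The function \eqref{defK} continues to a bisolution in $(N\times N)\setminus\diag$.
\end{prop}

We begin with continuation across a hypersurface.

\begin{lem}\label{lem:loc}
Let $\phi_1$ and $\phi_2$ be Carleman weights at $x_0$ and $y_0$, vanishing at these points. Let $\Psi$ be a smooth function such that $\Psi(x_0,y_0)=0$ and $\Psi(x,y)\ge\phi_1(x)+\phi_2(y)$ near $z_0=(x_0,y_0)$. Then every bisolution $K$ in the part $\{\Psi>0\}$ of a neighborhood of $z_0$ continues to a full neighborhood of $z_0$.
\end{lem}

\begin{proof}
Use coordinates centered at $x_0$ and $y_0$. Condition \eqref{horm} is open, so we may subtract small quadratic terms from the weights and assume that
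$$
\Psi\ge\Phi+c(|x|^2+|y|^2),\qquad\Phi:=\phi_1(x)+\phi_2(y),
$$
on a product $X\times Y$ of small balls on which \eqref{carl} holds. Choose a neighborhood $\mathcal N\Subset X\times Y$ of $z_0$ such that $\mathcal N\cap\{\Phi>0\}$ is connected, and $\eta\in C_0^\iy(X\times Y)$ with $\eta=1$ on $\mathcal N$. Fix $\de>0$ so small that $\Psi\ge\Phi+2\de$ on $\supp\nabla\eta$ and that $\Phi>\de$ somewhere in $\mathcal N$. Let $\chi$ be smooth, with $\chi=0$ for $\Psi\le\de/2$ and $\chi=1$ for $\Psi\ge\de$. Put
$$
A_1:=\eta P_x(\chi K),\qquad A_2:=\eta P_y(\chi K),\qquad F:=P_yA_1-P_xA_2.
$$
Then $A_1\in L_2(X)\otimes H_0^2(Y)$ and $A_2\in H_0^2(X)\otimes L_2(Y)$, and both vanish for $\Psi>\de$. Since $P_x$ and $P_y$ commute, the function $F\in L_2$ is supported in $\supp\nabla\eta\cap\{\Psi\le\de\}\subset\{\Phi\le-\de\}$. In the norms $\|f\|_\tau:=\|e^{\tau\Phi}f\|_{X\times Y}$, we thus have
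$$
\|A_1\|_\tau\le Ce^{\de\tau},\qquad\|F\|_\tau\le Ce^{-\de\tau}.
$$

By \eqref{carl} and the elliptic estimate, $P_1$ maps $H_0^2(X)$ isomorphically onto a closed subspace of $L_2(X,e^{2\tau\phi_1})$. Let $\Pi_\tau$ be the orthogonal projection onto the orthogonal complement of this subspace. It acts in the variable $x$, commutes with $P_y$, and annihilates $P_xA_2$. Hence $P_y\Pi_\tau A_1=\Pi_\tau F$, and the Carleman estimate in $y$ gives
$$
\|\Pi_\tau A_1\|_\tau\le Ce^{-\de\tau}.
$$
Define $w_\tau\in H_0^2(X)\otimes H_0^2(Y)$ by $P_xw_\tau=A_1-\Pi_\tau A_1$. Then
$$
P_x(w_{\tau+1}-w_\tau)=\Pi_\tau A_1-\Pi_{\tau+1}A_1,\qquad P_x(P_yw_\tau-A_2)=F-\Pi_\tau F.
$$
The norms $\|\cdot\|_\tau$ and $\|\cdot\|_{\tau+1}$ are equivalent uniformly in $\tau$. So the Carleman estimate in $x$ yields
$$
\|w_{\tau+1}-w_\tau\|_\tau+\|P_yw_\tau-A_2\|_\tau\le Ce^{-\de\tau},\qquad\|w_\tau\|_\tau\le Ce^{\de\tau}.
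$$
Consequently, as $\tau\to\iy$ through the integers, $w_\tau$ converges in $L_{2,loc}(\{\Phi>-\de\})$ to a function $w$ such that $P_xw=A_1$, $P_yw=A_2$, and $w=0$ for $\Phi>\de$.

The function $\chi K-w$ is a bisolution in $\mathcal N\cap\{\Phi>-\de\}$, and it equals $K$ for $\Phi>\de$. By unique continuation, it equals $K$ in $\mathcal N\cap\{\Phi>0\}$. Since $\nabla\Psi(z_0)=\nabla\Phi(z_0)\ne0$, the same is then true in the part $\{\Psi>0\}$ of a small neighborhood of $z_0$.
\end{proof}

In negative curvature, Lemma~\ref{lem:loc} applies to all level sets of the distance.

\begin{lem}\label{lem:hart}
Identify a chart of $N$ with a neighborhood of a closed ball $\overline W\subset\mathbb R^n$. Let $\hat g$ be a complete metric of negative sectional curvature on $\mathbb R^n$, conformal to $g$ near $\overline W$, and let $\hat d$ be its distance. Put $\R=W\times W$, and let $r_*>0$. Then every bisolution $K$ near $\partial\R\cap\{\hat d>r_*\}$ continues to a bisolution near $\overline\R\cap\{\hat d>r_*\}$.
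\end{lem}

\begin{proof}
All geometric notions in this proof refer to $\hat g$. By the Cartan--Hadamard theorem, $\hat d$ is smooth off the diagonal, and both of its partial gradients are unit vectors.

Call $r\ge r_*$ admissible if there is a bisolution $K_r$ near $\overline\R\cap\{\hat d>r\}$ that equals $K$ near $\partial\R\cap\{\hat d>r\}$. Such $K_r$ is unique, because moving $y$ away from $x$ along a geodesic joins any point of the first set to the second one. Large $r$ are trivially admissible. By uniqueness, the infimum $r$ of the admissible numbers is admissible. Suppose that $r>r_*$. We claim that $K_r$ continues to every point $z_0=(x_0,y_0)\in\overline\R$ with $\hat d(z_0)=r$.

First, let $z_0\in\R$. Let $\gamma$ be the geodesic from $x_0$ to $y_0$, let $m$ be its midpoint, and put $\Sigma=\exp_m(\dot\gamma^\perp)$. The hypersurface $\Sigma$ separates $x_0$ from $y_0$. Hence, near $z_0$,
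\begin{equation}\label{split}
\hat d(x,y)-r\ge\phi(x)+\phi(y),\qquad\phi:=\hat d(\cdot,\Sigma)-r/2.
\end{equation}
By triangle comparison, $m$ is the unique nearest point of $\Sigma$ both for $x_0$ and for $y_0$. In particular, $\phi(x_0)=\phi(y_0)=0$. The second fundamental form of $\Sigma$ vanishes at $m$. So the $\Sigma$-Jacobi fields along either half of $\gamma$ are the normal Jacobi fields $\xi$ with $\xi'=0$ at $m$. Measuring the arc length $t>0$ from $m$, we have for such $\xi\not\equiv0$
$$
\xi'(t)\cdot\xi(t)=\int_0^t\bigl(|\xi'|^2-\sec(\dot\gamma,\xi)|\xi|^2\bigr)\,ds>0.
$$
Thus there are no focal points, $\phi$ is smooth near $x_0$ and $y_0$, and $\Hess\phi$ is positive definite on $(\nabla\phi)^\perp$ at these points. Also $\Hess\phi(\nabla\phi,\nabla\phi)=0$. Therefore \eqref{horm} holds at both points, and the claim follows from \eqref{split} and Lemma~\ref{lem:loc}.

Next, let $z_0\in\partial\R$, say $y_0\in\partial W$. The function $K$ is given near $z_0$. Since $\nabla_x\hat d\ne0$, there is a vector field near $z_0$ which is tangent to the level sets of $\hat d$ and whose $y$-component is the outward radial field of the ball $W$. Its trajectories join every point of $\overline\R\cap\{\hat d>r\}$ close to $z_0$ with $\partial\R\cap\{\hat d>r\}$, inside $\overline\R$ and inside the domain of $K$. Hence the germs of $K_r$ and $K$ agree at such points, and $K$ itself is the required continuation.

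The germs obtained in this way are locally compatible. Indeed, at the points of $\R$ they are determined by $K_r$, and at the points of $\partial\R$ they are the germs of $K$. So we get a bisolution near the compact set $\overline\R\cap\{\hat d\ge r\}$, equal to $K$ near $\partial\R\cap\{\hat d\ge r\}$. By compactness, some number less than $r$ is admissible. This contradiction shows that $r=r_*$.
\end{proof}

Let us return to the function \eqref{defK}. Denote by $V_1$ the union of the open sets $U$ such that $G_1$ continues from $(U\times O)\setminus\diag$ to a bisolution in $(U\times N)\setminus\diag$. Since $N\setminus\{x\}$ is connected, these continuations are unique and define one bisolution in $(V_1\times N)\setminus\diag$. Define $V_2$ symmetrically, by continuing $G_2$ from $(O\times U)\setminus\diag$ to $(N\times U)\setminus\diag$. By \eqref{defK}, $O\subset V_1\cap V_2$. Let $V$ be the component of $V_1\cap V_2$ containing $O$. For $y\in V$, the two continuations agree for $x\in O\setminus\{y\}$, and so for all $x$ in the connected set $V\setminus\{y\}$. Thus $K$ is now a bisolution in
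$$
\mathcal X:=\bigl((V\times N)\cup(N\times V)\bigr)\setminus\diag.
$$

We have to prove that $V=N$. Suppose the contrary. Then there is a small geodesic ball $B\subset V$ whose boundary contains a point $x_0\notin V$. Choose coordinates with $x_0=0$ in which $B$ is locally given by $x_n>-|x'|^2$, $x'=(x_1,\dots,x_{n-1})$. Let $W=\{|x|<b\}$ be so small that $\overline W$ lies in this chart and $O\not\subset\overline W$. Put
$$
Y:=N\setminus\{|y|\le b/2\},\qquad Y':=N\setminus\{|y|\le3b/4\}.
$$
Both sets are connected. The following lemma provides the boundary values for Lemma~\ref{lem:hart}.

\begin{lem}\label{lem:cross}
There is a neighborhood $U\subset\{|x|<b/2\}$ of $x_0$ such that $K$ continues to a bisolution in $\mathcal X\cup(U\times Y')\cup(Y'\times U)$.
\end{lem}

\begin{proof}
Take a geodesic ball $B_R\subset B$ with $x_0\in\partial B_R$, so small that $\overline{B_{2R}}\subset\{|x|<b/2\}$, and a ball $Y_0\Subset O\cap Y$. Let $\mathcal H\subset L_2(Y)$ be the Hilbert space of solutions of $P_2u=0$. The restriction operator $\mathcal H\to L_2(Y_0)$ is compact and injective. Choose an orthonormal basis $\{e_j\}$ of $\mathcal H$ that is orthogonal in $L_2(Y_0)$, and put $s_j=\|e_j\|_{Y_0}$. For every $k$, this operator is a product of $k$ restrictions of solutions to relatively compact subdomains, and each factor has singular values $O(j^{-1/n})$. Hence $\sum s_j^\sigma<\iy$ for all $\sigma>0$. By (B), $\|e_j\|_{Y'}\le Cs_j^\theta$.

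The functions
$$
a_j(x):=s_j^{-2}\int_{Y_0}K(x,y)\overline{e_j(y)}\,dy,\qquad x\in B_{2R},
$$
satisfy $P_1a_j=0$ and $\|a_j\|_{B_{2R}}\le Cs_j^{-1}$. For $x\in B_R$, they are the Fourier coefficients of $K(x,\cdot)\in\mathcal H$, so $\|a_j\|_{B_{R-\eps}}\le C_\eps$ for every $\eps>0$. By (C) with $\kappa=\theta/2$, there is $\eps>0$ such that $\|a_j\|_{B_{R+\eps}}\le Cs_j^{-\theta/2}$. Therefore the series $\sum a_j(x)e_j(y)$ converges in $L_2(B_{R+\eps}\times Y')$ to a bisolution, which equals $K$ on $B_R\times Y'$. Unique continuation in $x$ shows that it equals $K$ for $y\in V\cap Y'$. Then unique continuation in $y$ shows that it equals $K$ for $x\in V\cap B_{R+\eps}$.

The same argument applies with the variables interchanged. The two continuations are compatible, since $U\times Y'$ and $Y'\times U$ are disjoint.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cont}]
We have $\overline W\cap\{x_n\ge0\}\subset B\cup\{x_0\}$. By compactness, there is a small $\eta>0$ such that
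\begin{equation}\label{shallow}
\overline W\cap\{x_n>-3\eta\}\subset B\cup U,\qquad\{|x|<2\eta\}\subset U.
\end{equation}
Extend $g$ from a neighborhood of $\overline W$ to a metric on $\mathbb R^n$ that is Euclidean outside a compact set, and put
$$
g_p:=\exp(2pe^{\mu x_n})\,g.
$$
This metric is complete, since $g_p\ge g$. For a suitable $\mu$ and all large $p$, its curvature is negative everywhere. On the compact set this follows from Lemma~\ref{lem:conf}, and outside it the first two terms on the right of \eqref{curv} vanish. Let $d_p$ be the distance of $g_p$.

Using straight segments, we get
$$
d_p(x,y)\le r_p:=C\exp(pe^{-3\mu\eta}),\qquad x,y\in\overline W\cap\{x_n\le-3\eta\},
$$
with $C$ independent of $p$. Let $(x,y)\in\partial(W\times W)$ and $d_p(x,y)>r_p$. By \eqref{shallow}, one of the two points lies in $B\cup U$. If it lies in $B$, then $(x,y)\in\mathcal X$. If it lies in $U$, then the other point lies in $\partial W\subset Y'$. In both cases $K$ is defined near $(x,y)$ by Lemma~\ref{lem:cross}. So Lemma~\ref{lem:hart} continues $K$ from these boundary points to $(\overline W\times\overline W)\cap\{d_p>r_p\}$.

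Put $U_0=\{|x|<\eta\}$, and let $0<\eps<\eta$. If $x\in U_0$ and $|x-y|>\eps$, then every curve from $x$ to $y$ has an arc of Euclidean length $\eps$ in $\{x_n>-2\eta\}$. Hence
$$
d_p(x,y)\ge c\,\eps\exp(pe^{-2\mu\eta})>r_p
$$
for all $p\ge p(\eps)$. Gluing with $K$ along $U_0\times\partial W$, we obtain a bisolution for $x\in U_0$ and all $y\in N$ outside the closed $\eps$-ball around $x$. It equals $G_1$ for $y\in O\setminus\overline W$. By unique continuation in $y$, these functions agree for different $\eps$, and the resulting bisolution in $(U_0\times N)\setminus\diag$ equals $G_1$ for all $y\in O\setminus\{x\}$.

Thus $x_0\in V_1$, and symmetrically $x_0\in V_2$. Since $x_0\in\overline V$, it follows that $x_0\in V$. This contradiction proves that $V=N$.
\end{proof}

\section{Singularity on the Diagonal}

Proposition~\ref{prop:cont} gives no information on the growth of $K$ near the diagonal. In this section, we prove that only the weakest singularity is possible.

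\begin{prop}\label{prop:sing}
For a.e. $x\in N$, there is a number $\sigma(x)$ such that $K(x,y)=\sigma(x)G_2(x,y)$ for all $y\ne x$.
\end{prop}

For $\hat g=e^{2\vv}g$, we have
$$
(-\Delta_{\hat g}+\hat q_j)\bigl(e^{-(n-2)\vv/2}u\bigr)=e^{-(n+2)\vv/2}P_ju,
$$
where $\hat q_j-e^{-2\vv}q_j$ is a smooth function independent of $j$. Under this change, $G_1$, $G_2$ and $K$ are all multiplied by $e^{-(n-2)(\vv(x)+\vv(y))/2}$. So we may prove the proposition in any conformal metric. Fix a ball $O'\Subset O$. Take a Morse function on $N$, and move its finitely many critical points into $O'$ by a diffeomorphism. By Lemma~\ref{lem:conf} and a constant rescaling, we may assume that
\begin{equation}\label{neg}
\sec_g\le-1\quad\text{on }N\setminus O'.
\end{equation}

Put $w:=K-G_2$. Then $w=0$ for $x\in O$, and off the diagonal
\begin{equation}\label{eqw}
P_yw=0,\qquad(\Delta_x-\Delta_y)w=(q_1(x)-q_2(y))w+(q_1(x)-q_2(x))G_2.
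\end{equation}
Fix $r_0\in(0,1)$ less than the injectivity radius and less than $d(O',N\setminus O)$.

\begin{lem}\label{lem:energy}
For $0<r<r_0/2$,
$$
\iint_{r<d(x,y)<2r}|w|^2\,dx\,dy\le Cr^{3-n}.
$$
\end{lem}

\begin{proof}
{\it Step 1: the energy identity.} Equip $N\times N$ with the indefinite metric $\langle\cdot,\cdot\rangle=g\oplus(-g)$. Its connection is the product connection, and its gradient is $Df=(\nabla_xf,-\nabla_yf)$. We work in the tube $0<d\le r_0$, with the coordinates
$$
y=\exp_x(r\omega),\qquad(x,\omega)\in SN,
$$
where $SN$ is the unit tangent bundle. Let $\gamma(t)=\exp_x(t\omega)$, $0\le t\le r$. The vector field
$$
Z:=Dd=-(\dot\gamma(0),\dot\gamma(r))
$$
satisfies $Zd=0$, and in these coordinates $-Z$ is the generator of the geodesic flow on $SN$. By Liouville's theorem, $Z$ preserves the measure $\mathfrak m=r^{n-1}dr\,dx\,d\omega$. This measure is the image of the natural measure on $TN$ under $(x,\xi)\mapsto(x,\exp_x\xi)$. Hence $\mathfrak m=a^2\,dx\,dy$, where $a$ is positive and smooth, including on the diagonal.

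Put $v:=w/a$, and let $\Div_{\mathfrak m}$ be the divergence with respect to $\mathfrak m$. Then
$$
F:=\Div_{\mathfrak m}Dv=a^{-1}(\Delta_x-\Delta_y)w-a^{-1}v\,(\Delta_x-\Delta_y)a.
$$
Denote $\|f\|_r^2:=r^{n-1}\int_{SN}|f(x,\exp_xr\omega)|^2\,dx\,d\omega$. By \eqref{eqw} and \eqref{estG},
\begin{equation}\label{estF}
\|F\|_r\le C\|v\|_r+Cr^{1-n/2}.
\end{equation}
Consider the vector field
$$
J:=\mathrm{Re}\,\bigl(\overline{Zv}\,Dv\bigr)-\tfrac12\langle Dv,D\bar v\rangle Z.
$$
It belongs to $W^{1,1}_{loc}$, since $v\in H^2_{loc}\cap C^1$. In its divergence, the two terms containing $\Hess v$ cancel. As $\Div_{\mathfrak m}Z=0$ and $Zd=0$, we obtain
$$
\Div_{\mathfrak m}J=\mathrm{Re}\,\bigl(\overline{Zv}\,F\bigr)+\Hess d\,(Dv,D\bar v),\qquad Jd=|Zv|^2.
$$
Put
$$
E(r):=\|Zv\|_r^2,\qquad Q(r):=r^{n-1}\int_{SN}\Hess d\,(Dv,D\bar v)\,dx\,d\omega.
$$
The divergence theorem between two level sets of $d$ shows that $E$ is locally absolutely continuous on $(0,r_0]$ and that
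\begin{equation}\label{dE}
E'(r)\ge Q(r)-\|F\|_r\,E(r)^{1/2}\quad\text{a.e.}
\end{equation}

{\it Step 2: positivity.} Since $v=0$ for $x\in O$, it suffices to consider $x\notin O$. Then \eqref{neg} holds along $\gamma$. Identify the tangent spaces along $\gamma$ by parallel transport, and let $\alpha$ and $\beta$ be the components of $\nabla_xv$ and $\nabla_yv$ normal to $\dot\gamma$. Let $\xi$ be the complex normal Jacobi field with $\xi(0)=\alpha$, $\xi(r)=-\beta$. The second variation formula, applied to its real and imaginary parts, gives
\begin{equation}\label{hess}
\Hess d\,(Dv,D\bar v)\ge\int_0^r\bigl(|\xi'|^2+|\xi|^2\bigr)dt\ge c\Bigl(\frac{|\alpha+\beta|^2}{r}+r|\beta|^2\Bigr).
\end{equation}
In particular, $Q\ge0$.

Now consider $v_r(x,\omega):=v(x,\exp_xr\omega)$ as a function on $SN$. A unit tangent vector of $SN$ corresponds to a Jacobi field $\zeta$ along $\gamma$ with $|\zeta(0)|^2+|\zeta'(0)|^2=1$ and $\zeta'\perp\dot\gamma$. The derivative of $v_r$ along this vector equals
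$$
(\nabla_xv+\nabla_yv)\cdot\zeta(0)+\nabla_yv\cdot(\zeta(r)-\zeta(0)).
$$
The vector $\zeta(r)-\zeta(0)$ is normal to $\dot\gamma$ and has length $O(r)$. Hence
$$
|\nabla v_r|\le|Zv|+|\alpha+\beta|+Cr|\beta|.
$$
The manifold $SN$ is compact and connected, and $v_r$ vanishes on its fixed open subset $\{x\in O\}$. The Poincar\'e inequality and \eqref{hess} therefore imply
\begin{equation}\label{poin}
\|v\|_r^2\le C\bigl(E(r)+rQ(r)\bigr).
\end{equation}

{\it Step 3: integration.} Substituting \eqref{estF} and \eqref{poin} into \eqref{dE} and using Young's inequality, we get
$$
E'\ge\tfrac12Q-CE-Cr^{2-n}.
$$
Multiply by $e^{Cr}$ and integrate from $r$ to $r_0$. Since $E(r_0)$ is finite and $n\ge2$, this yields
$$
E(r)+\int_r^{r_0}Q(s)\,ds\le Cr^{2-n}.
$$
Together with \eqref{poin}, it gives $\int_r^{2r}\|v\|_s^2\,ds\le Cr^{3-n}$, as required.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sing}]
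Put $r_k=2^{-k}r_0$, $k\ge2$. By Lemma~\ref{lem:energy}, the function
$$
x\mapsto\sum_kr_k^{n-5/2}\int_{r_k<d(x,y)<2r_k}|w(x,y)|^2\,dy
$$
is integrable. Fix a point $x$ at which it is finite. The interior estimate for $P_2w(x,\cdot)=0$ gives
$$
|w(x,y)|\le C_x\,d(x,y)^{5/4-n}.
$$
In particular, $w(x,\cdot)\in L_s(N)$ for some $s>1$. Let $u\in C^\iy(N)$ vanish at $x$, and let $\chi_r$ be a standard cutoff at scale $r$, equal to one near $x$. Then $P_2(\chi_ru)=O(r^{-1})$, so
$$
\int_Nw(x,y)P_2u(y)\,dy=\int_Nw(x,y)P_2(\chi_ru)(y)\,dy=O(r^{1/4}),\qquad r\to0.
$$
Hence the left-hand side is zero. It follows that, for an arbitrary smooth $u$, it equals $c_0(x)u(x)$ with a number $c_0(x)$ independent of $u$. By density, this remains true for $u=P_2^{-1}f$, $f\in L_\iy(N)$. Thus $w(x,\cdot)=c_0(x)G_2(x,\cdot)$, and we take $\sigma=1+c_0$.
\end{proof}

\section{Proofs}

\begin{proof}[Proof of Theorem~\ref{thm:green}]
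For each $x_1\in N$ there is $y_1\ne x_1$ with $G_2(x_1,y_1)\ne0$. By Proposition~\ref{prop:sing}, $\sigma=K(\cdot,y_1)/G_2(\cdot,y_1)$ a.e. near $x_1$. Hence $\sigma\in W^{2,s}(N)$ for all $s<\iy$. By \eqref{defK}, $\sigma=1$ in $O$. The equation $P_x(\sigma G_2)=0$ now reads
$$
2\nabla\sigma(x)\cdot\nabla_xG_2(x,y)=\bigl((q_1-q_2)\sigma-\Delta\sigma\bigr)(x)\,G_2(x,y)\quad\text{for a.e. }(x,y).
$$
Both kernels are integrable by \eqref{estG}. Multiplying by $P_2u(y)$, $u\in C^\iy(N)$, and integrating in $y$, we obtain
$$
2\nabla\sigma\cdot\nabla u=\bigl((q_1-q_2)\sigma-\Delta\sigma\bigr)u\quad\text{a.e.}
$$
The choice $u=1$ gives $(q_1-q_2)\sigma=\Delta\sigma$. Then $\nabla\sigma\cdot\nabla u=0$ for all $u$, so $\sigma\equiv1$. Consequently, $q_1=q_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cal}]
Embed $(\Omega,g)$ into a closed connected Riemannian manifold $N$ of the same dimension, and put $O=N\setminus\Omega$. Extend $q_1$ and $q_2$ by a common function $q_0\in L_\iy(O)$.

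We first choose $q_0$ so that both operators $P_j$ are invertible. They are Fredholm of index zero, and for each $j$ the set of suitable $q_0$ is open. To see that it is dense, take in a given open ball of $L_\iy(O)$ an element $q_0$ minimizing $\dim\ker P_j$. This dimension does not change under the perturbations $q_0+tf$, $f\in L_\iy(O)$, with small $t$. So every $u\in\ker P_j$ is included in an analytic family of solutions of $(P_j+tf)u_t=0$. Differentiating at $t=0$ and integrating against $u$, we get $\int_Ofu^2=0$. Hence $u=0$ in $O$, and $u\equiv0$ by unique continuation. Thus both sets are open and dense, and we take $q_0$ in their intersection.

For $f_1,f_2\in C_0^\iy(O)$, the functions $u_j=P_j^{-1}f_j$ solve the homogeneous equations in $\Omega$. The resolvent identity and \eqref{orth} give
$$
\int_Nf_1\,(P_2^{-1}-P_1^{-1})f_2=\int_\Omega(q_1-q_2)u_1u_2=0.
$$
So $G_1=G_2$ on $O\times O$, and Theorem~\ref{thm:green} applies.
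\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gsd}]
Let $A_\la\colon H^1(\Omega)\to H^1(\Omega)^*$ be the operator of the symmetric bilinear form
$$
\mathfrak a_\la(u,v)=\int_\Omega\bigl(\nabla u\cdot\nabla v+(q-\la)uv\bigr)+\int_{\partial\Omega}huv.
$$
On every ray $\arg\la=\mathrm{const}\in(0,2\pi)$, the trace inequality gives, for large $|\la|$,
\begin{equation}\label{coer}
|\mathfrak a_\la(u,\bar u)|\ge c\bigl(\|\nabla u\|_\Omega^2+|\la|\,\|u\|_\Omega^2\bigr)\ge c'|\la|^{1/2}\|u\|_{\partial\Omega}^2.
\end{equation}
Hence $\|M(\la)\|=O(|\la|^{-1/2})$ on each of these rays. Fix a regular point $\la_*$. Then $A_\la=A_{\la_*}(I-zT)$, $z=\la-\la_*$, where $T$ belongs to the Schatten class of any integer order $m>n/2$. Both $\det_m(I-zT)$ and $\det_m(I-zT)(I-zT)^{-1}$ are entire functions of finite order \cite[Section~XI.9]{DS63}. So every matrix element of $M-\tilde M$ is a quotient of entire functions of finite order. By equality of the GSD it has no poles, and therefore it is an entire function of finite order. Divide the plane by finitely many of the above rays into sufficiently narrow sectors. The Phragm\'en--Lindel\"of and Liouville theorems then give $M\equiv\tilde M$.

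Let $u$ and $\tilde u$ solve the equations of $L$ and $\tilde L$ with the Robin data $f$ and $\tilde f$ in $L_2(\partial\Omega)$. By symmetry of the forms,
\begin{equation}\label{ident}
\int_\Omega(q-\tilde q)u\tilde u+\int_{\partial\Omega}(h-\tilde h)u\tilde u=\int_{\partial\Omega}f\,(\tilde M(\la)-M(\la))\tilde f=0.
\end{equation}
Since $L_2(\partial\Omega)$ is dense in $H^{-1/2}(\partial\Omega)$, the left-hand side vanishes for all $H^1$-solutions of the two equations, provided that $\la$ is outside both spectra.

Fix smooth Dirichlet data $\psi$ and $\tilde\psi$ for $u$ and $\tilde u$, and let $\la\to-\iy$. For any $H^1$-extension $u_0$ of $\psi$, we have $\mathfrak a_\la(u,\bar u)=\mathfrak a_\la(u,\bar u_0)$, so \eqref{coer} yields
$$
\|u\|_\Omega^2\le C\bigl(|\la|^{-1}\|\nabla u_0\|_\Omega^2+\|u_0\|_\Omega^2\bigr).
$$
As $\|u_0\|_\Omega$ can be made arbitrarily small, $\|u\|_\Omega\to0$. The same is true for $\tilde u$. Thus \eqref{ident} gives $\int_{\partial\Omega}(h-\tilde h)\psi\tilde\psi=0$, whence $h=\tilde h$. Now, for any fixed $\la$ outside the spectra, \eqref{ident} is the condition \eqref{orth} for the potentials $q-\la$ and $\tilde q-\la$. By Theorem~\ref{thm:cal}, $q=\tilde q$.
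\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:stab}]
Suppose that the assertion fails for some $\eps$, and take a sequence of counterexamples with $\de\to0$. Along a subsequence, all four coefficients converge weak-$*$ in $L_\iy$, and hence strongly in $H^{-1}$. So the two limit problems are different.

The products of two functions from the unit ball of $H^1(\Omega)$ form a relatively compact set in $L_1(\Omega)$, and the products of their traces do so in $L_1(\partial\Omega)$. Therefore the operators $A_\la$ and $\tilde A_\la$ converge in norm. It follows that the Weyl operators of the two limit problems agree at all but finitely many points of $\Gamma$, and so identically. This contradicts Theorem~\ref{thm:gsd}.
\end{proof}

\end{document}
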